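\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CM}{\mathcal{C}_M}
\newcommand{\wt}[1]{\widetilde{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Log}{Log}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{fact}[definition]{Fact}
\newtheorem{question}[definition]{Question}

\begin{document}

\begin{abstract}
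We determine the regularity of the dynamic rays (hairs) and the parameter rays of the exponential family $z\mapsto e^z+\kappa$. Except for the evident cases arising from real maps, no ray contains a real-analytic arc. Nevertheless, all rays belong to one quasianalytic Denjoy--Carleman class. Its weights are given by the derivative of the inverse of a transexponential function, and their order of growth cannot be lowered on any arc of a non-exceptional ray. It follows that Walker's smooth Abel function of the exponential is nowhere analytic, and that the compact arcs of all rays are definable in a single polynomially bounded o-minimal structure.
\end{abstract}

\title{Regularity of exponential rays}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F10, 26E10 (primary); 30D05, 39B12, 03C64 (secondary)}
\maketitle

\section{Introduction}

In the 1980s, Devaney and Krych \cite{DK} discovered that points escaping to infinity under a complex exponential map are arranged along curves, now called hairs or dynamic rays. Similar curves, the parameter rays, appear in the parameter plane of the family $E_\kappa(z)=e^z+\kappa$. The two kinds of rays were constructed in full generality by Schleicher and Zimmer \cite{SZ} and by F\"orster and Schleicher \cite{FS}, and they play the role that external rays play for polynomials. External rays are real-analytic, being images of radii under a conformal map. No such map is available for exponentials. Viana \cite{V} proved in 1988 that hairs are of class $C^\infty$, and parameter rays are known to be differentiable \cite{FS}. To our knowledge, it has remained open whether any ray is analytic, leaving aside those that come from the real axis. A real version of the problem goes back to Walker \cite{W}, who built a $C^\infty$ solution of Abel's equation for $\exp$ and left its analyticity undecided.

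In this paper, we settle both problems and find the order of growth of the derivatives of a ray. Our starting point is taken from Krapp and Kuhlmann \cite{KK}. They obtain transexponential functions, that is, solutions of $T(x+1)=\exp(T(x))$, by prescribing $T$ on a fundamental domain and propagating it along orbits. Over $\R$, their function is $C^1$ but not $C^2$, and its derivative is an explicit product of towers. One derivative is all that we need. In the coordinate $L=T^{-1}$, the iterates modelling the dynamics on a ray are uniformly bi-Lipschitz, and we deduce that the $k$-th derivative of a ray is governed by $L'(k)^{-k}$. Rays are quasianalytic because $L$ is unbounded, and they fail to be analytic because $L$ grows more slowly than the logarithm. The closest earlier idea known to us is due to \'Ecalle \cite{E1,E2}. He introduced transfinite Denjoy classes of `cohesive' functions and, as we recall it, asserts that real conjugacies between germs of exponential growth are cohesive and in general not analytic. The expectation that weights like ours should occur is thus his, although we use none of his results.

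The paper is organised as follows. Section~\ref{sec:prelim} introduces the function $L$, the associated class $\CM$ and the rays, and states the problem (Question~\ref{qu}). In Section~\ref{sec:abel}, we estimate iterates in the coordinate $L$. In Section~\ref{sec:upper}, we represent rays by nested logarithms (Construction~\ref{con}) and show that every dynamic ray and every parameter ray is a regular curve of class $\CM$ (Theorem~\ref{thm:upper}). Section~\ref{sec:lower} provides the matching lower bound, which holds in every parametrisation (Theorem~\ref{thm:lower}). Finally, in Section~\ref{sec:cons} we determine all analytic arcs on rays (Theorem~\ref{thm:main}), answer Walker's question (Corollary~\ref{cor:walker}) and draw consequences for the geometry of rays (Corollary~\ref{cor:tame}).

\section{Preliminaries}\label{sec:prelim}

We write $\N=\{1,2,\ldots\}$. For the maps $\exp$, $E_\kappa$ and $F$ (defined below), a superscript denotes an iterate. The principal logarithm is denoted by $\Log$, and $\|\cdot\|_I$ is the supremum norm on $I$. We equip $\C^2$ with the maximum norm. Smooth means $C^\infty$, and an \textbf{analytic arc} is the image of a non-degenerate interval under an injective real-analytic map with non-vanishing derivative.

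\subsection{The cislogarithm}

Let $L\colon[1,\infty)\to[0,\infty)$ be given by
\[
L(y)=\log y\quad(1\le y\le e),\qquad L(e^y)=L(y)+1\quad(y\ge1).
\]
This is the inverse of the real transexponential of \cite[Example~3.3]{KK}, called the \textbf{cislogarithm} there. It is an increasing $C^1$ bijection (cf.\ \cite[Lemma~3.4]{KK}). We set
\[
\Lambda(y)=1/L'(y)\qquad\text{and}\qquad P(y)=\Lambda(y)/y .
\]
Then $\Lambda(y)=y$ on $[1,e]$ and $\Lambda(e^y)=e^y\Lambda(y)$ for $y\geq 1$. Explicitly,
\[
\Lambda(y)=y\cdot\log y\cdot\log\log y\cdots,
\]
where the product stops at the last factor that is at least $1$.

\begin{lemma}\label{lem:P}
The function $P$ is non-decreasing and unbounded, and $P(y)/y$ is non-increasing. In particular, $1\le P(y)\le y$.
\end{lemma}

\begin{proof}
The function $\Lambda$ is continuous and piecewise smooth. Let $\mu=\Lambda'/\Lambda$. We have $\mu(y)=1/y$ on $(1,e)$ and $\mu(y)=(1+\mu(\log y))/y$ for $y>e$. By induction over the intervals between consecutive iterates $\exp^n(1)$, we obtain $0\le\mu\le1$. Now $P=1$ on $[1,e]$ and $P(y)=\Lambda(\log y)$ for $y\ge e$. Hence $P$ is unbounded, and $yP'(y)/P(y)=\mu(\log y)\in[0,1]$ on the smooth pieces beyond $e$.
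\end{proof}

\subsection{Denjoy--Carleman classes}

Let $M_0=1$ and
\[
M_k=\Lambda(1)\cdots\Lambda(k)=k!\,P(1)\cdots P(k).
\]
For $j\le k$, Lemma~\ref{lem:P} gives $P(j)\ge jP(k)/k$. Since $k!\ge(k/e)^k$, we obtain
\begin{equation}\label{eq:M}
e^{-k}k!\,P(k)^k\le M_k\le\Lambda(k)^k .
\end{equation}
A smooth map $f$ on an open subset of $\R^d$ is \textbf{of class $\CM$} if on each compact set it satisfies $|\partial^\alpha f|\le C^{|\alpha|+1}M_{|\alpha|}$ for some $C$ and all multi-indices $\alpha$. The sequence $M_k/k!$ is logarithmically convex by Lemma~\ref{lem:P}. Moreover, as $L'$ is decreasing and $L$ is unbounded,
\[
\sum_{k\ge1}\frac{M_{k-1}}{M_k}=\sum_{k\ge1}L'(k)=\infty .
\]
These two properties have the following known consequences.

\begin{fact}\label{fact:DC}
\begin{enumerate}[label=(\roman*)]
\item The class $\CM$ contains the real-analytic maps and is closed under sums, products and composition. The inverse and implicit function theorems hold in $\CM$ (see \cite{Ko} and \cite[Section~4]{BM}).
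\item A function of class $\CM$ on an interval vanishes identically if all its derivatives vanish at one point (Denjoy--Carleman theorem).
\item The expansion $\R_{\CM}$ of the real field by the restrictions to $[-1,1]^d$ of all functions of class $\CM$ near $[-1,1]^d$, for all $d\in\N$, is o-minimal and polynomially bounded \cite{RSW}.
\end{enumerate}
\end{fact}

\subsection{Rays}

Let $F(t)=e^t-1$ and $x_n(t)=F^n(t)$. On $(0,\infty)$, the functions $x_n$ are convex with $x_n'\ge1$, and they tend to infinity with $n$. In order to treat both kinds of rays at once, we let $\kappa\colon\C\to\C$ be either a constant function or the identity, and we set
\[
z_n(\zeta)=E_{\kappa(\zeta)}^{\,n}(\zeta).
\]

\begin{definition}\label{def:ray}
Let $s=(s_n)_{n\ge0}$ be a sequence of integers and let $J\subseteq(0,\infty)$ be an open interval. Suppose that for each $t\in J$ there is $t_1\in(0,t)$ with $|s_n|\le x_n(t_1)$ for all large $n$. A continuous map $\gamma\colon J\to\C$ is a \textbf{ray} with \textbf{address} $s$ if
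\[
d_n(t):=z_n(\gamma(t))-2\pi i s_n-x_n(t)\longrightarrow0\qquad(n\to\infty)
\]
locally uniformly on $J$. It is a \textbf{dynamic ray} of $E_\kappa$ if $\kappa$ is constant, and a \textbf{parameter ray} otherwise.
\end{definition}

The dynamic rays of \cite{SZ} and the parameter rays of \cite{FS}, parametrised by potential and without their endpoints, are rays in this sense. This is the asymptotic estimate established in those papers, transported to $E_\kappa$ by a translation. We need no further property of them. Every ray is injective, since $x_n(t)-x_n(t')\to0$ forces $t=t'$.

\begin{question}\label{qu}
Which rays contain an analytic arc?
\end{question}

With a ray we associate the entire functions
\[
w_n=z_n-2\pi is_n\qquad\text{and}\qquad a_n=2\pi is_n-\kappa .
\]
They satisfy
\begin{equation}\label{eq:rec}
e^{w_n}=w_{n+1}+a_{n+1},\qquad |a_n'|\le1,\qquad w_n(\gamma(t))=x_n(t)+d_n(t).
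\end{equation}
The complex conjugate $\overline\gamma$ is again a ray, with address $-s$. Its coefficients at $\overline{\gamma(t)}$ are the conjugates of the numbers $a_n(\gamma(t))$.

\section{Iterates in the Abel coordinate}\label{sec:abel}

The cislogarithm conjugates $\exp$ to a translation, and it very nearly does the same for $F$. This tells us how far $t$ must move in order to change $x_n(t)$ by a given factor.

\begin{lemma}\label{lem:abel}
Let $t\ge20$, $n\ge0$, $r\ge0$ and $y=x_n(t)$. Then the following hold:
\begin{enumerate}[label=(\roman*)]
\item $L'(t)\le(L\circ x_n)'(t)\le2L'(t)$.
\item $x_n(t+r)\ge y\,\bigl(1+rP(y)/\Lambda(t)\bigr)$.
\item If $20rP(y)\le1$, then $x_n(t+r)\le\frac54y$.
\item If $8rP(y)\le\log y$, then $x_n(t+r)\le y^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\ge20$, the identity $\Lambda(e^x)=e^x\Lambda(x)$ gives
\[
(L\circ F)'(x)=L'(x)\,\frac{\Lambda(e^x)}{\Lambda(e^x-1)} .
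\]
By Lemma~\ref{lem:P}, the quotient lies between $1$ and $(1-e^{-x})^{-2}$. Since $\prod_{j\ge0}(1-e^{-x_j(t)})^{-2}\le2$, the chain rule yields (i). In particular, $x_n'(t)\ge\Lambda(y)/\Lambda(t)$, and (ii) follows by convexity.

By (i) and $L'\le1$, we have $L(x_n(t+r))-L(y)\le2r$. On the other hand,
\[
L(\tfrac54y)-L(y)\ge\frac{y}{4\Lambda(\frac54y)}\ge\frac{4}{25P(y)},
\]
which proves (iii). Finally, $P(y^2)=\Lambda(2\log y)\le4\Lambda(\log y)=4P(y)$. Hence
\[
L(y^2)-L(y)=\int_y^{y^2}\frac{dv}{vP(v)}\ge\frac{\log y}{4P(y)},
\]
which proves (iv).
\end{proof}

\begin{lemma}\label{lem:norm}
Let $\gamma\colon J\to\C$ be a ray and let $t_0\in J$. There are a compact interval $K\subseteq J$ with $t_0$ in its interior, an open disc $U\supseteq\gamma(K)$ and $N\in\N$ such that for all $n\ge N$, $t\in K$ and $\zeta\in U$ we have
\begin{gather}
x_n(t)\ge20,\qquad|a_{n+1}(\zeta)-1|\le e^{x_n(t)/4},\qquad|d_n(t)|\le e^{-x_n(t)/2},\label{eq:norm}\\
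d_n(t)=\Log\Bigl(1+\bigl(a_{n+1}(\gamma(t))-1+d_{n+1}(t)\bigr)e^{-x_n(t)}\Bigr).\label{eq:d}
\end{gather}
\end{lemma}

\begin{proof}
Take $t_1<t_0$ as in Definition~\ref{def:ray}. Choose $K$ with $t_2:=\min K>t_1$, and choose any disc $U\supseteq\gamma(K)$. We have $x_n(t_2)-x_n(t_1)\to\infty$ and therefore $x_n(t_2)/x_n(t_1)\to\infty$. As $|a_{n+1}-1|\le2\pi e^{x_n(t_1)}+O(1)$ on $U$, the first two inequalities hold for large $n$. For large $n$ we also have $|d_n|\le1$ on $K$. Then \eqref{eq:rec} and $x_{n+1}=e^{x_n}-1$ give \eqref{eq:d}, whence $|d_n|\le2(e^{x_n/4}+1)e^{-x_n}\le e^{-x_n/2}$.
\end{proof}

To \textbf{normalise} $\gamma$ at $t_0$ means to replace $w_n,a_n$ by $w_{n+N},a_{n+N}$ and to use $x_N(t)$ as the new parameter. We keep the letters $\gamma$, $t_0$ and $K$. The change of parameter is analytic with derivative at least $1$. Afterwards, \eqref{eq:rec}, \eqref{eq:norm} and \eqref{eq:d} hold for all $n\ge0$. Since $K$ may be shrunk and $N$ increased, two rays on $J$ can be normalised simultaneously.

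The next lemma controls the functions $w_n$ off the ray.

\begin{lemma}\label{lem:growth}
Let $\gamma$ be normalised at $t_0$, and set $\zeta_0=\gamma(t_0)$ and $y_n=x_n(t_0)$. Then for every $R>0$ and all sufficiently large $n$,
\[
|\zeta-\zeta_0|\le R/P(y_n)\quad\text{implies}\quad|w_n(\zeta)-w_n(\zeta_0)|\le y_n^2 .
\]
\end{lemma}

\begin{proof}
For $r\ge0$, let $g_n(r)=x_n(t_0+r)-y_n$. This function is convex, vanishes at $0$ and satisfies $g_{n+1}=e^{y_n}(e^{g_n}-1)$. Let $\varepsilon_n=|d_n(t_0)|$. Define
\[
B_0=\max_{|\zeta-\zeta_0|\le1}|w_0'(\zeta)|,\qquad B_{n+1}=e^{\varepsilon_n}B_n+1/x_{n+1}'(t_0).
\]
Both $\sum\varepsilon_n$ and $\sum1/x_n'(t_0)$ converge, so the $B_n$ have an upper bound $B$. We claim that $|w_n(\zeta)-w_n(\zeta_0)|\le g_n(B_nr)$ whenever $r=|\zeta-\zeta_0|\le1$. This is clear for $n=0$. Inductively, \eqref{eq:rec} and convexity give
\begin{align*}
|w_{n+1}(\zeta)-w_{n+1}(\zeta_0)|&\le e^{y_n+\varepsilon_n}\bigl(e^{g_n(B_nr)}-1\bigr)+r=e^{\varepsilon_n}g_{n+1}(B_nr)+r\\
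&\le g_{n+1}(e^{\varepsilon_n}B_nr)+r\le g_{n+1}(B_{n+1}r).
\end{align*}
For large $n$ we have $R/P(y_n)\le1$ and $8BR\le\log y_n$. It remains to apply Lemma~\ref{lem:abel}~(iv).
\end{proof}

\section{Quasianalytic parametrisations}\label{sec:upper}

We now solve the recursion \eqref{eq:d} by successive approximation. Such approximations by logarithms are the usual way of constructing rays \cite{V,SZ}. Our concern is the size of the complex discs on which they are holomorphic.

\begin{construction}\label{con}
Let $\gamma$ be a normalised ray. For $\zeta\in U$ and complex $t$, consider the maps
\[
\varphi_j(d)=\Log\Bigl(1+\bigl(a_{j+1}(\zeta)-1+d\bigr)e^{-x_j(t)}\Bigr).
\]
Fix $t_*\in K$ and $n\in\N$. Set $y_j=x_j(t_*)$ and
\[
D_n=\bigl\{t\in\C\bigm| |t-t_*|\le1/(20P(y_{n-1}))\bigr\}.
\]
The Taylor coefficients of $x_j$ at $t_*$ are non-negative. Hence Lemma~\ref{lem:abel}~(iii) shows that for $j<n$ and $t\in D_n$,
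\[
|x_j(t)-y_j|\le x_j(t_*+|t-t_*|)-y_j\le y_j/4 .
\]
For $|d|\le1$, \eqref{eq:norm} now gives $|(a_{j+1}(\zeta)-1+d)e^{-x_j(t)}|\le2e^{-y_j/2}$. Consequently,
\begin{equation}\label{eq:contr}
|\varphi_j(d)|\le4e^{-y_j/2}\le1\qquad\text{and}\qquad|\varphi_j'(d)|\le\tfrac12 .
\end{equation}
Let $\Phi_0(\zeta,t)=t$ and $\Phi_n(\zeta,t)=t+\varphi_0\circ\cdots\circ\varphi_{n-1}(0)$. By \eqref{eq:contr}, the functions $\Phi_n$ and $\Phi_{n-1}$ are holomorphic on $U\times D_n$, where they satisfy
\begin{equation}\label{eq:diff}
|\Phi_n-\Phi_{n-1}|\le4e^{-y_{n-1}/2}.
\end{equation}
In particular, $\Phi=\lim_n\Phi_n$ exists uniformly on $U\times K$ and is holomorphic in $\zeta$. For $t\in K$ and $\zeta=\gamma(t)$, \eqref{eq:d} says that $d_0(t)=\varphi_0\circ\cdots\circ\varphi_{n-1}(d_n(t))$. Using \eqref{eq:contr} and letting $n\to\infty$, we obtain
\begin{equation}\label{eq:implicit}
w_0(\gamma(t))=\Phi(\gamma(t),t)\qquad(t\in K).
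\end{equation}
\qed
\end{construction}

\begin{lemma}\label{lem:Phi}
On the interior of $U\times K$, the function $\Phi$ is of class $\CM$ and $\partial_t\Phi\ne0$.
\end{lemma}

\begin{proof}
Let $k\in\N$ and $y=y_{n-1}$. By \eqref{eq:diff} and Cauchy's estimate,
\begin{equation}\label{eq:cauchy}
|\partial_t^k(\Phi_n-\Phi_{n-1})(\zeta,t_*)|\le4\,k!\,(20P(y))^ke^{-y/2}.
\end{equation}
By Lemma~\ref{lem:P} and the inequality $(v/k)^k\le e^v$ for $v\geq 0$,
\[
P(y)^k\le P(k)^k\max\{1,y/k\}^k\le(4P(k))^ke^{y/4}.
\]
Thus \eqref{eq:cauchy} is at most $4\,k!\,(80P(k))^ke^{-y/4}$. Summing over $n$ and using \eqref{eq:M}, we see that $\Phi$ is smooth in $t$ with $|\partial_t^k\Phi|\le C^{k+1}M_k$, uniformly on $U\times K$. Cauchy's estimate in $\zeta$ and the inequality $j!\,M_k\le M_{j+k}$ give the bounds for mixed derivatives. Finally, \eqref{eq:cauchy} for $k=1$ yields
\[
|\partial_t\Phi-1|\le\sum_{j\ge0}80\,y_je^{-y_j/2}<\tfrac12,
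\]
because $y_0\ge20$.
\end{proof}

For parameter rays, we also need transversality. Statements of this kind are known (cf.\ \cite{FS,UZ}). We include a proof by the quadratic differential method of Levin \cite{Le}.

\begin{lemma}\label{lem:trans}
Let $z_n(\zeta)=E_\zeta^n(\zeta)$ and suppose that $\Re z_n(\zeta_0)\to\infty$. Then the sequence $z_n'(\zeta_0)$ is unbounded.
\end{lemma}

\begin{proof}
Let $f(z)=e^{z+\zeta_0}$ and $p_n=z_n(\zeta_0)-\zeta_0$. Then $p_0=0$ and $p_{n+1}=f(p_n)$, and the $p_n$ are pairwise distinct. Set $c_0=1$ and $c_n=(p_1\cdots p_n)^{-1}$. Since $c_np_n=c_{n-1}$ and $\log|p_n|=O(|p_{n-1}|)$, the series $\sum|c_n|$, $\sum|c_np_n|$ and $\sum_{n\geq 1}|c_np_n|\log|p_n|$ converge.

From $z_{n+1}'=e^{z_n}z_n'+1$ we obtain $c_nz_n'(\zeta_0)=c_0+\cdots+c_n$. Assume that the $z_n'(\zeta_0)$ are bounded. Then
\begin{equation}\label{eq:sums}
\sum_{n\ge0}c_n=0\qquad\text{and hence}\qquad\sum_{n\ge0}c_np_n=0 .
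\end{equation}
Consider $q(z)=\sum_{n\ge0}c_n/(z-p_n)$, a meromorphic function whose poles are exactly the $p_n$. By \eqref{eq:sums}, we have $q=\sum c_nq_{p_n}$, where
\[
q_a(z)=\frac1{z-a}+\frac{a-1}{z}-\frac{a}{z-1}=\frac{a(a-1)}{z(z-1)(z-a)} .
\]
Each $q_a$ is integrable over $\C$. Splitting the integral at $|z|=|a|/2$ shows that $\int_\C|q_a|=O(|a|\log|a|)$ as $a\to\infty$. Thus $\sum c_nq_{p_n}$ converges absolutely in $L^1(\C)$, and we may periodise it term by term. Write $w=f(z)$. The partial fraction expansion of $\coth$ and \eqref{eq:sums} give, almost everywhere,
\begin{align*}
\sum_{k\in\Z}q(z+2\pi ik)&=\sum_{n\ge0}\frac{c_n}2\coth\frac{z-p_n}2=\sum_{n\ge0}\frac{c_np_{n+1}}{w-p_{n+1}}\\
&=\sum_{n\ge0}\frac{c_np_n^2}{w-p_n}=\sum_{n\ge0}c_n\Bigl(\frac{w^2}{w-p_n}-w-p_n\Bigr)=w^2q(w).
\end{align*}
Now $f$ maps the strip $S=\{0\le\Im z<2\pi\}$ bijectively onto $\C\setminus\{0\}$, with Jacobian $|w|^2$. Hence
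\[
\int_S\Bigl|\sum_kq(z+2\pi ik)\Bigr|=\int_\C|q|=\int_S\sum_k|q(z+2\pi ik)| .
\]
So the triangle inequality is an equality almost everywhere on $S$. The meromorphic function $q(z+2\pi i)/q(z)$ is therefore positive almost everywhere on $S$, and thus constant. It follows that every point of $2\pi i\Z$ is a pole of $q$, contradicting $\Re p_n\to\infty$.
\end{proof}

\begin{theorem}\label{thm:upper}
Every dynamic ray and every parameter ray $\gamma$ is of class $\CM$, and $\gamma'$ vanishes nowhere. In particular, for each compact interval $K\subseteq J$ we have $\|\gamma^{(k)}\|_K^{1/k}=O(\Lambda(k))$.
\end{theorem}

\begin{proof}
By Fact~\ref{fact:DC}~(i), we may normalise $\gamma$ at a given point $t_0$. Let $\zeta_0=\gamma(t_0)$ and $H(\zeta,t)=w_0(\zeta)-\Phi(\zeta,t)$. Then $H(\gamma(t),t)=0$ by \eqref{eq:implicit}. By Lemma~\ref{lem:Phi}, $H$ is of class $\CM$ and $\partial_tH\ne0$. In view of the implicit function theorem in $\CM$ and the continuity of $\gamma$, it suffices to show that $\partial_\zeta H(\zeta_0,t_0)\ne0$.

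For a dynamic ray, $\Phi$ does not depend on $\zeta$. Moreover, $w_0$ differs by a constant from an iterate of $E_\kappa$, which has no critical points. This settles the dynamic case.

For a parameter ray, fix $t=t_0$ and set
\[
v_n(\zeta)=x_n(t_0)+\lim_{m\to\infty}\varphi_n\circ\cdots\circ\varphi_m(0).
\]
By \eqref{eq:contr}, $v_n$ is holomorphic on $U$ and $|v_n-x_n(t_0)|\le1$. Hence the sequence $v_n'(\zeta_0)$ is bounded. We have $v_0=\Phi(\cdot,t_0)$ and $e^{v_n}=v_{n+1}+a_{n+1}$. Also $v_n(\zeta_0)=w_n(\zeta_0)$, as in \eqref{eq:implicit}. Comparing with \eqref{eq:rec}, we obtain
\[
(w_{n+1}-v_{n+1})'(\zeta_0)=e^{w_n(\zeta_0)}(w_n-v_n)'(\zeta_0).
\]
If $\partial_\zeta H(\zeta_0,t_0)=0$, then $w_n'(\zeta_0)=v_n'(\zeta_0)$ for all $n$. This contradicts Lemma~\ref{lem:trans}.
\end{proof}

\section{Lower bounds for derivatives}\label{sec:lower}

We now compare two rays over the same interval. At step $n$, their normalised orbits differ by roughly $e^{-x_n(t)}$. This quantity decays so abruptly in $t$ that it cannot be matched by a function with small derivatives. The tool for making this precise is the following case of the two-constants theorem \cite[Section~4.3]{Ra}.

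\begin{fact}\label{fact:two}
There is an absolute constant $\theta\in(0,1)$ with the following property. Let $\rho>0$ and let $\chi$ be holomorphic on the disc $|u|<4\rho$. If $|\chi|\le B$ on this disc and $|\chi|\le\eta\le B$ on $[\rho,2\rho]$, then $|\chi(0)|\le\eta^\theta B^{1-\theta}$.
\end{fact}

Here $\theta$ is the harmonic measure of $[1,2]$ at $0$ in $\{|u|<4\}\setminus[1,2]$. Below, a tilde marks the data belonging to $\wt\gamma$.

\begin{theorem}\label{thm:lower}
Let $\gamma,\wt\gamma\colon J\to\C$ be rays such that
\begin{equation}\label{eq:sep}
\limsup_{n\to\infty}\,\bigl|a_n(\gamma(t))-\wt a_n(\wt\gamma(t))\bigr|>0\qquad\text{for every }t\in J.
\end{equation}
Let $I$ be a compact interval and let $\tau\colon I\to J$ be continuous and non-constant. If $\Gamma=(\gamma\circ\tau,\wt\gamma\circ\tau)\colon I\to\C^2$ is smooth, then
\[
\limsup_{k\to\infty}\frac{\|\Gamma^{(k)}\|_I^{1/k}}{\Lambda(k)}>0 .
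\]
\end{theorem}

\begin{proof}
Assume that the quotient tends to $0$. This assumption is preserved when we shrink $I$ or make an affine change of the variable $u\in I$.

\emph{Choice of a base point.} After reflecting $I$ if necessary, there are $\alpha<\beta$ in $I$ and $c>0$ with $\tau(\alpha)-c\alpha<\tau(\beta)-c\beta$. Let $\tau(u)-cu$ attain its minimum over $[\alpha,\beta]$ at $u_0$. Then $u_0<\beta$ and $\tau(u)\ge\tau(u_0)+c(u-u_0)$ on $[u_0,\beta]$. Normalise both rays at $t_0=\tau(u_0)$, which preserves this inequality. After changing $u$ and shrinking $I$, we may thus assume that
\[
I=[0,\delta],\qquad\tau(0)=t_0,\qquad\tau(I)\subseteq K,\qquad\tau(u)\ge t_0+u .
\]

\emph{The difference of the orbits.} Let $\Psi_n(\zeta,\xi)=w_n(\zeta)-\wt w_n(\xi)$. Then $\Psi_n(\Gamma(u))=d_n(\tau(u))-\wt d_n(\tau(u))$, so by \eqref{eq:norm},
\begin{equation}\label{eq:small}
|\Psi_n(\Gamma(u))|\le2e^{-x_n(\tau(u))/2}.
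\end{equation}
Evaluating \eqref{eq:d} for both rays at $t_0$, we get
\[
e^{x_n}\bigl(e^{d_n}-e^{\wt d_n}\bigr)=(a_{n+1}-\wt a_{n+1})+(d_{n+1}-\wt d_{n+1}).
\]
The last bracket tends to $0$. By \eqref{eq:sep}, there are therefore $c_0>0$ and infinitely many $n$ with
\begin{equation}\label{eq:large}
|\Psi_n(\Gamma(0))|\ge c_0e^{-x_n(t_0)}.
\end{equation}

\emph{Approximation by a polynomial.} Set $A=4/\theta$ and define $\varepsilon>0$ by $8e\varepsilon A\Lambda(t_0)=e^{-A}$. By assumption, there is $C$ with $\|\Gamma^{(j)}\|_I\le C(\varepsilon\Lambda(j))^j$ for all $j\in\N$. Hence
\begin{equation}\label{eq:coeff}
\|\Gamma^{(j)}\|_I/j!\le C(e\varepsilon P(j))^j .
\end{equation}
Let $n$ be a large index satisfying \eqref{eq:large}, and put
\[
y=x_n(t_0),\qquad k=\lceil y\rceil,\qquad\rho=A\Lambda(t_0)/P(y).
\]
As $n$ is large, $2\rho\le\delta$. Since $P(k)\le2P(y)$, we have
\begin{equation}\label{eq:ratio}
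e\varepsilon P(j)|u|\le e^{-A}<\tfrac12\qquad\text{for }j\le k\text{ and }|u|\le4\rho .
\end{equation}
Let $Q$ be the Taylor polynomial of $\Gamma$ at $0$ of degree less than $k$. By \eqref{eq:coeff} and \eqref{eq:ratio},
\begin{equation}\label{eq:taylor}
|\Gamma(u)-Q(u)|\le Ce^{-Ay}\qquad(0\le u\le2\rho),
\end{equation}
and for complex $u$ with $|u|\le4\rho$,
\[
|Q(u)-\Gamma(0)|\le Ce\varepsilon|u|\sum_{j\ge1}2^{1-j}P(j).
\]
The series converges by Lemma~\ref{lem:P}. Thus there is $R\ge1$, independent of $n$, such that the closed bidisc $\Delta$ of radius $R/P(y)$ about $\Gamma(0)$ contains both $Q(\{|u|\le4\rho\})$ and $\Gamma([0,2\rho])$.

Apply Lemma~\ref{lem:growth} to both rays, with $2R$ in place of $R$. For large $n$, it shows that $|\Psi_n|\le3y^2$ on $\Delta$. By Cauchy's estimate, it also shows that both partial derivatives of $\Psi_n$ are bounded on $\Delta$ by $y^2P(y)/R\le y^3$.

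\emph{The contradiction.} The function $\chi=\Psi_n\circ Q$ is entire, and $|\chi|\le3y^2$ for $|u|\le4\rho$. For $u\in[\rho,2\rho]$, Lemma~\ref{lem:abel}~(ii) gives
\[
x_n(\tau(u))\ge x_n(t_0+\rho)\ge Ay .
\]
So \eqref{eq:small} and \eqref{eq:taylor} imply, for such $u$ and large $n$,
\[
|\chi(u)|\le2e^{-Ay/2}+2y^3Ce^{-Ay}\le3e^{-Ay/2}.
\]
Now $\chi(0)=\Psi_n(\Gamma(0))$ and $\theta A/2=2$. Hence Fact~\ref{fact:two} and \eqref{eq:large} yield
\[
c_0e^{-y}\le3y^2e^{-2y},
\]
which is false for large $n$.
\end{proof}

\section{Analytic arcs and further consequences}\label{sec:cons}

We first compare a ray with its mirror image. Note that $\Im a_n=2\pi s_n-\Im\kappa$. Thus $\Im a_n(\zeta)\to0$ if and only if there is $m\in\Z$ such that $\Im\kappa(\zeta)=2\pi m$ and $s_n=m$ for all large $n$. We call such a point $\zeta$ of a ray \textbf{exceptional}.

\begin{proposition}\label{prop:sharp}
Let $\gamma\colon J\to\C$ be a ray and let $I$ be a compact interval. Let $\sigma\colon I\to\C$ be a smooth non-constant map whose image lies in $\gamma(J)$ and contains no exceptional point. Then
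\[
\limsup_{k\to\infty}\frac{\|\sigma^{(k)}\|_I^{1/k}}{\Lambda(k)}>0 .
\]
\end{proposition}

\begin{proof}
We may shrink $I$ so that $\sigma$ is injective. By Baire's theorem, we may further assume that $\sigma(I)\subseteq\gamma(K)$ for some compact $K\subseteq J$. Then $\tau=\gamma^{-1}\circ\sigma$ is continuous and injective. Let $J'$ be the interior of $\tau(I)$. The restrictions of $\gamma$ and $\overline\gamma$ to $J'$ satisfy \eqref{eq:sep}, since their coefficients differ by $2i\Im a_n$. Now apply Theorem~\ref{thm:lower} to $\Gamma=(\sigma,\overline\sigma)$ on a compact interval in the interior of $I$.
\end{proof}

This leads to the answer to Question~\ref{qu}.

\begin{theorem}\label{thm:main}
\begin{enumerate}[label=(\roman*)]
\item Let $\gamma$ be a dynamic ray of $E_\kappa$ with address $s$. Suppose that there is $m\in\Z$ with $\Im\kappa=2\pi m$ and $s_n=m$ for all large $n$. Then $\gamma$ locally parametrises an analytic arc, which some iterate of $E_\kappa$ maps into the line $\R+2\pi im$. In all other cases, $\gamma$ contains no analytic arc.
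\item Every analytic arc contained in a parameter ray lies in one of the lines $\R+2\pi im$ with $m\in\Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
A real-analytic map $\sigma$ on a compact interval $I$ satisfies $\|\sigma^{(k)}\|_I^{1/k}=O(k)$, and $k=o(\Lambda(k))$ by Lemma~\ref{lem:P}. By Proposition~\ref{prop:sharp}, each subarc of an analytic arc on a ray therefore contains an exceptional point. This proves the last assertion of (i). It also proves (ii), as the exceptional points of a parameter ray lie in the closed set $\R+2\pi i\Z$.

In the remaining case of (i), normalise $\gamma$ with $N$ so large that $s_n=m$ for $n\ge N$. Then all $a_n$ are real, so $\Phi$ is real for real $t$. By \eqref{eq:implicit}, the locally biholomorphic map $E_\kappa^N$ sends $\gamma(K)$ into $\R+2\pi im$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:upper} and Proposition~\ref{prop:sharp} together show that on every non-degenerate compact arc $\gamma(K)$ without exceptional points,
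\[
0<\limsup_{k\to\infty}\,L'(k)\,\|\gamma^{(k)}\|_K^{1/k}<\infty .
\]
No smooth reparametrisation makes this limit superior vanish. In particular, such an arc lies in none of Denjoy's classical quasianalytic classes, whose weights are $(k\log k\cdots\log_jk)^k$ with $\log_j$ a fixed iterate of the logarithm.\qed
\end{remark}

Next we compare two real rays. Walker \cite{W} considers the conjugacy
\[
h(x)=\lim_{n\to\infty}F^{-n}(\exp^n(x))\qquad(x\in\R)
\]
between $\exp$ and $F$. His Abel function of $\exp$ is $\alpha\circ h$, where $\alpha$ is a real-analytic solution of $\alpha(F(t))=\alpha(t)+1$ on $(0,\infty)$ with $\alpha'>0$.

\begin{corollary}\label{cor:walker}
The functions $h$ and $\alpha\circ h$ are of class $\CM$, and they are analytic on no interval.
\end{corollary}

\begin{proof}
Let $h_n=F^{-n}\circ\exp^n$. For $y\ge0$ we have $0\le F^{-1}(e^y)-y\le e^{-y}$, and $F^{-1}$ is increasing and $1$-Lipschitz on $[0,\infty)$. Hence
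\[
0\le h_{n+1}(x)-h_n(x)\le e^{-\exp^n(x)}\qquad\text{whenever }\exp^n(x)\ge0.
\]
Thus $h$ is continuous and positive, $h\circ\exp=F\circ h$, and $h(y)-y\to0$ as $y\to\infty$. It follows that $F^n(h(x))-\exp^n(x)\to0$ locally uniformly. So $h$ is injective, and $\gamma=h^{-1}$ is a dynamic ray of $E_0$ with address $(0,0,\ldots)$. By Theorem~\ref{thm:upper} and Fact~\ref{fact:DC}~(i), both $h$ and $\alpha\circ h$ are of class $\CM$.

The identity map $\wt\gamma(t)=t$ is a dynamic ray of $E_{-1}=F$ with the same address. Here $a_n=0$ and $\wt a_n=1$. Theorem~\ref{thm:lower}, applied with $\tau=h$, shows that $x\mapsto(x,h(x))$ is analytic on no interval. As $\alpha$ has an analytic inverse, the same holds for $\alpha\circ h$.
\end{proof}

Although rays are almost never analytic, they share the finiteness properties of analytic curves.

\begin{corollary}\label{cor:tame}
\begin{enumerate}[label=(\roman*)]
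\item The restriction of any ray to a compact interval is definable in the polynomially bounded o-minimal structure $\R_{\CM}$, which depends neither on the parameter nor on the address.
\item Let $\gamma$ be a ray without exceptional points. Let $f\ne0$ be a real-valued real-analytic function on a connected open set containing $\gamma(J)$. Then the zeros of $f\circ\gamma$ are isolated. In particular, a compact arc of $\gamma$ meets each line and each circle in a finite set.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:upper} and Fact~\ref{fact:DC}~(iii). For (ii), assume that the zeros of $f\circ\gamma$ accumulate at a point of $J$. All derivatives of $f\circ\gamma$ vanish there by Rolle's theorem, so $f\circ\gamma=0$ by Fact~\ref{fact:DC}~(i) and (ii). Since $f\ne0$, there is a largest $m$ such that all partial derivatives of $f$ of order at most $m$ vanish on $\gamma(J)$. One of those of order $m$ has a non-zero gradient at some point of $\gamma(J)$. Near this point its zero set is an analytic arc, and $\gamma$ traverses a subarc of it. This contradicts Proposition~\ref{prop:sharp}.
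\end{proof}

\end{document}
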